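\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmi}{Theorem}[section]
\newtheorem{cori}[thmi]{Corollary}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\pa}{\pi_{\mathrm{alg}}}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
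\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fR}{\mathfrak R}\newcommand{\fX}{\mathfrak X}
\newcommand{\sM}{\mathsf M}
\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title{Local-global compatibility for crystalline representations of $\GL_n$ with arbitrary Hodge filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be an absolutely irreducible $p$-adic Galois representation coming from a definite unitary group. Suppose that it is crystalline, with generic Frobenius eigenvalues, at a $p$-adic place with completion $K$. Breuil and Ding attach to its filtered $\varphi$-module $D$ a locally analytic representation $\pi(D)$ of $\GL_n(K)$. They conjecture that $\pi(D)$, and no other representation of this family, embeds in the Hecke eigenspace of $\rho$ in completed cohomology, and they embed a direct summand of $\pi(D)$ under the Taylor--Wiles hypotheses. We prove the whole conjecture, with no condition on $p$ or on the residual representation, when the ramification index of $K$ is prime to $n$. For arbitrary $K$ we only need $\rho$ to remain absolutely irreducible over the $p$-cyclotomic tower. In particular, for $K=\Qp$ the eigenspace determines the local Galois representation without any Taylor--Wiles hypothesis.
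\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $n\geq 2$. Let $F/F^+$ be a CM extension in which all places above $p$ split. Consider a unitary group over $F^+$ which is compact at infinity and becomes $\GL_n$ over $F$. Choose a place $\wp\mid p$ of $F^+$ and a place $\wt\wp\mid\wp$ of $F$, and put $K:=F_{\wt\wp}$ and $G:=\GL_n(K)$. Fix a sufficiently small tame level, and a locally algebraic type at each of the other $p$-adic places. The completed $H^0$, with coefficients in a large finite extension $E$ of $\Qp$, is then an admissible Banach representation of $G$. It is denoted $\widehat S_{\xi,\tau}(U^\wp,E)$ in \cite[\S 3.1]{BD25}, whose setting and normalizations we keep throughout. Let $\Pi$ be its space of locally $\Qp$-analytic vectors.

Let $\fm$ be the Hecke ideal of an automorphic representation occurring in $\Pi$, and let $\rho$ be its Galois representation. As in \cite{BD25}, we always assume that $\rho$ is absolutely irreducible, that $r:=\rho\vert_{\Gal(\ol K/K)}$ is crystalline, and that the eigenvalues of $\varphi^f$ on $D:=D_{\mathrm{cris}}(r)$ satisfy
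\begin{equation}\label{generic}
\varphi_j\varphi_k^{-1}\notin\{1,p^f\}\quad\text{for }j\neq k,
\end{equation}
where $f$ is the residue degree of $K$. Each embedding $\sigma:K\hookrightarrow E$ gives an $n$-dimensional filtered $\varphi^f$-module $D_\sigma$. The locally algebraic vectors of $\Pi[\fm]$ form a sum of $m\geq1$ copies of an irreducible representation $\pa$. They record the Frobenius eigenvalues and the Hodge--Tate weights, but not the position of the Hodge filtration.

Breuil and Ding \cite{BD25} construct a representation which does record it. It has three layers:
\[
\pi(D)=\Big[\ \pa\ \ \Big\vert\ \ \bigoplus_{\sigma,I}C_{\sigma,I}\ \ \Big\vert\ \ \pa^{\oplus(2^n-1-n(n+1)/2)[K:\Qp]}\ \Big].
\]
Here $I$ runs through the non-empty proper subsets of the set of eigenvalues, and the $C_{\sigma,I}$ are irreducible Orlik--Strauch representations. The first two layers form a subrepresentation $\pi_R(D)$. (All our representations are those of \cite{BD25} twisted by $\varepsilon^{n-1}\circ\det$, where $\varepsilon$ is the cyclotomic character.) Intersect the span of the eigenvectors indexed by $I$ with the step of codimension $\vert I\vert$ of the Hodge filtration on $D_\sigma$. The pair $(\sigma,I)$ is \emph{critical} if the intersection is non-zero, and \emph{very critical} if it has dimension at least $2$. One has
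\[
\pi(D)=\pi(D)^\flat\oplus\bigoplus_{(\sigma,I)\text{ very critical}}W_{\sigma,I},
\]
where $W_{\sigma,I}$ is the non-split extension of $\pa$ by $C_{\sigma,I}$. Conjecture 3.1.1 of \cite{BD25} predicts that $\pi(D)^{\oplus m}$ embeds in $\Pi[\fm]$, and that $\pi(D')$ embeds only if $D'_\sigma\cong D_\sigma$ for all $\sigma$.

The following was known. Under the Taylor--Wiles hypotheses, $\pi_R(D)$ embeds in $\Pi[\fm]$ by \cite{BH20} and \cite{BHS19}. The first copy of $\pa$ outside the socle was found in \cite{HHS25}, for $n=3$ and $r$ split. Ding \cite{Di25} treated the case where no pair is critical. For general $D$, and under the Taylor--Wiles hypotheses, \cite[Thm.~3.5.1]{BD25} embeds $(\pi(D)^\flat)^{\oplus m}$, and \cite[Cor.~3.5.3]{BD25} deduces that $\Pi[\fm]$ determines the $D_\sigma$. The very critical summands are obtained there only with unknown multiplicities and up to an unknown extension, and the uniqueness only among those $D'$ which have the same critical and very critical pairs as $D$. See \cite{He26a}, \cite{He26b} for work on some non-crystalline representations.

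We replace the Taylor--Wiles hypotheses by the single condition
\begin{equation}\label{star}\tag{$*$}
\rho\vert_{\Gal(\ol F/F(\zeta_{p^\infty}))}\text{ is absolutely irreducible.}
\end{equation}
It follows from the Taylor--Wiles hypotheses. More importantly, \emph{it is automatic when the ramification index of $K/\Qp$ is prime to $n$} (Lemma \ref{automatic}), for instance when $K=\Qp$.

\begin{thmi}[\S\ref{proofs}]\label{main}
Assume \eqref{star}. Then Conjecture 3.1.1 of \cite{BD25} holds. More precisely:
\begin{enumerate}
\item The inclusion $\pa^{\oplus m}\subset\Pi[\fm]$ extends to an injection $\pi(D)^{\oplus m}\hookrightarrow\Pi[\fm]$, and
\[\Hom_G\big(\pa,\Pi[\fm]/\pi(D)^{\oplus m}\big)=0.\]
\item Let $D'$ be a regular filtered $\varphi$-module of rank $n$ satisfying \eqref{generic}. Then $\pi(D')$ embeds in $\Pi[\fm]$ if and only if $\pi(D')^\flat$ does, if and only if $D'_\sigma\cong D_\sigma$ for all $\sigma$.
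\end{enumerate}
\end{thmi}

\begin{cori}
Under \eqref{star}, the representation $\Pi[\fm]$ determines all the $D_\sigma$. If $K=\Qp$, it determines $r$ with no further hypothesis.
\end{cori}

Thus $p$ may be $2$ and the residual representation may be reducible. Much of the theorem does not need \eqref{star} at all.

\begin{thmi}[\S\ref{proofs}]\label{always}
The following hold without assuming \eqref{star}.
\begin{enumerate}
\item The representation $\pi_R(D)^{\oplus m}$ embeds in $\Pi[\fm]$. The space $\Hom_G(C_{\sigma,I},\Pi[\fm])$ has dimension $m$ if $(\sigma,I)$ is critical, and is zero otherwise.
\item If $(\sigma,I)$ is very critical, every map $C_{\sigma,I}\to\Pi[\fm]$ extends to $W_{\sigma,I}$.
\item If $\pi(D')^\flat$ embeds in $\Pi[\fm]$, then $D'_\sigma\cong D_\sigma$ for all $\sigma$.
\end{enumerate}
\end{thmi}

The two theorems also prove \cite[Conj.~3.6.4]{BD25}. One case of \cite[Conj.~3.1.1]{BD25} is not settled here: the existence of the third layer of $\pi(D)^\flat$ when $\rho$ is induced from a non-trivial subextension of $F(\zeta_{p^\infty})/F$ unramified at $\wt\wp$. We use \eqref{star} only to quote Thorne's theorem \cite{Th22} that $H^1_f(F^+,\ad\rho)=0$, and Theorem \ref{main} holds whenever this group vanishes.

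Let us describe the proof, in which no patched module appears. For a fixed refinement, finite slope forms give an exact functor $\cM$ on the deformed category $\cO$, as in \cite{BHS19} and \cite{HHS25}. Let $L$ be the finite dimensional module occurring in $\pa$. For a simple reflection $s$, let $Y_s\supset L$ be the corresponding length two submodule of the dual Verma module. The Hodge flag of the universal Galois deformation has a Pl\"ucker coordinate $\Delta_s$ with respect to the refinement. We show that multiplication by $\Delta_s$ gives a map
\[\cM(Y_s)\longrightarrow\cM(L),\]
opposite in direction to the inclusion, and that this map is an isomorphism on fibres. It produces all of $\pi_R(D)^{\oplus m}$ from the classical forms. The obstruction to adding a copy of $\pa$ is then read off from Fontaine's operator. By Cramer's rule it is an adjugate matrix, and the same adjugates define $\pi(D)$. Non-critical, critical and very critical pairs are all treated by this one computation.

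The main point is the surjectivity of $\Delta_s$. We deduce it from the fact that the value of $\cM$ on the antidominant projective has finite projective dimension over the local model of \cite{BHS19}. A chain of zero divisors reduces this to the generic points of the root hyperplanes in weight space. There we need the vanishing of a Fontaine operator. The hyperplane of a non-simple root may contain no dominant weight, so we get this vanishing from a density statement for locally analytic functions on $G$ (Lemma \ref{density}).

The idea of comparing $\cM$ with sheaves on the Steinberg variety through the deformed category $\cO$ is due to Hellmann, Hernandez and Schraen \cite{HHS25}, who do this for patched modules and $n=3$. Proposition \ref{geometry}(iii) is a counterpart of Bezrukavnikov's cyclicity theorem \cite[Thm.~3.6.6]{BD25}; we prove it directly. That Fontaine's operator detects classical forms is an idea of Pan \cite{Pa22}.

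\medskip
We end with notation. Let $\Sigma$ be the set of embeddings $K\hookrightarrow E$. Let $T$, $B=TN$ and $B^-$ be the diagonal torus and the upper and lower Borel subgroups, $\delta_B$ the modulus character, and $N_0:=N(\cO_K)$. Put $\fg:=\mathfrak{gl}_n(K)\otimes_{\Qp}E$, with Cartan subalgebra $\mathfrak t$, Weyl group $W=S_n^\Sigma$, simple reflections $s_{i,\sigma}$, and half sum of positive roots $\varrho$. We take $\log p=0$. The ring of dual numbers is $E[\epsilon]$. The submodule of a module $M$ killed by $J$ is $M[J]$. Extensions of representations of $G$ are taken among admissible locally $\Qp$-analytic representations.

\section{The representation $\pi(D)$}

We recall the construction of $\pi(D)$ and rewrite it in terms of adjugate matrices. Nothing global is used in this section.

\subsection{Reminders}\label{reminders}

Let $k_{1,\sigma}>\dots>k_{n,\sigma}$ be the Hodge--Tate weights and $\Phi$ the set of eigenvalues of $\varphi^f$. Let $L$ be the algebraic representation of highest weight $\lambda:=(k_{j,\sigma}+j-1)_{j,\sigma}$. A refinement is an ordering $\fR=(\varphi_1,\dots,\varphi_n)$ of $\Phi$. It defines the unramified character $\chi_\fR:=\delta_B\cdot\boxtimes_j\mathrm{unr}(\varphi_j)\vert\cdot\vert_K^{j-1}$ of $T$. The socle of $(\Ind_{B^-}^G\lambda\chi_\fR\delta_B^{-1})^{\an}$ is $\pa=\pi_{\sm}\otimes L$, and the Jacquet module of $\pi_{\sm}$ is the direct sum of the distinct characters $\chi_\fR$.

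Put $\cH:=\bigoplus_{\varphi\in\Phi}\Hom(K^\times,E)$, and let $\cH_{\sm}$ be its subspace of smooth characters. Each refinement identifies $\cH$ with $\Hom(T,E)$. For $\sigma\in\Sigma$ and $I\subsetneq\Phi$, let $\psi_{\sigma,I}\in\cH$ have component $\sigma\circ\log$ at each $\varphi\notin I$, and $0$ elsewhere. For each $I$ fix a refinement $\fR$ which lists $I$ first. We use the following facts.

\begin{enumerate}[label=(L\arabic*)]
\item For $I\neq\emptyset$, the above principal series has a subrepresentation $V_{\sigma,I}$ which is a non-split extension of $C_{\sigma,I}$ by $\pa$. Here $C_{\sigma,I}$ is the constituent attached to the weight $s_{\vert I\vert,\sigma}\cdot\lambda$. The $C_{\sigma,I}$ are irreducible and pairwise non-isomorphic, and both $\Ext^1_G(\pa,C_{\sigma,I})$ and $\Ext^1_G(C_{\sigma,I},\pa)$ are lines (\cite[\S 2.1]{BD25}, \cite[Lemma 3.5(1)]{Di25}). We put $V_{\sigma,\emptyset}:=\pa$.
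\item Let $\wt V_{\sigma,I}$ be the closed subrepresentation of $(\Ind_{B^-}^G\lambda\chi_\fR\delta_B^{-1}(1+\psi_{\sigma,I}\epsilon))^{\an}$ generated by $E[\epsilon]\mathbf 1_{N_0}$. It is an extension of $\pa$ by $\epsilon V_{\sigma,I}$, with class $\ell_{\sigma,I}\in\Ext^1_G(\pa,V_{\sigma,I})$. For $I\neq\emptyset$, the image of this class in $\Ext^1_G(\pa,C_{\sigma,I})$ is non-zero (\cite[Prop.~2.1.8 and proof of Lemma 3.4.3]{BD25}).
\item The smooth self-extensions of $\pi_{\sm}$ are classified by $\cH_{\sm}$, the one of class $\gamma$ having Jacquet module $\bigoplus_\fR\chi_\fR(1+\gamma\epsilon)$. Moreover $\Ext^1_G(\pa,\pa)=\cH_{\sm}\oplus\bigoplus_\sigma E\ell_{\sigma,\emptyset}$ (\cite[Prop.~3.3]{Di25}).
\item $\Ext^1_G(\pa,W_{\sigma,I})=0$ (\cite[Lemma 3.5(2)]{Di25}; see the proof of \cite[Cor.~2.6.5]{BD25}).
\end{enumerate}

\subsection{Adjugates}

Let $F^i_\sigma\subset D_\sigma$ be the step of codimension $i$ of the Hodge filtration. For $\vert I\vert=i\geq1$, let $D_{\sigma,I}$ be the sum of the eigenlines indexed by $I$, and let $u:F^i_\sigma\to D_\sigma/D_{\sigma,I}$ be the natural map. Choose bases of its source and target, and put
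\[
\Delta_{\sigma,I}:=\det u,\qquad a_{\sigma,I}:\ D_\sigma\to D_\sigma/D_{\sigma,I}\xrightarrow{\ \mathrm{adj}(u)\ }F^i_\sigma\subset D_\sigma .
\]
This pair is well defined up to a common non-zero scalar. The pair $(\sigma,I)$ is critical exactly when $\Delta_{\sigma,I}=0$, and very critical exactly when $a_{\sigma,I}=0$. We also put $\Delta_{\sigma,\emptyset}:=1$ and $a_{\sigma,\emptyset}:=\mathrm{id}$.

Push $V_{\sigma,I}$ out along the endomorphism $\Delta_{\sigma,I}$ of $\pa$, and let $\pi_R(D)$ be the amalgamated sum of these push-outs over $\pa$. It comes with maps $q_{\sigma,I}:V_{\sigma,I}\to\pi_R(D)$ which restrict to $\Delta_{\sigma,I}$ on $\pa$. Put $c_{\sigma,I}:=(q_{\sigma,I})_*\ell_{\sigma,I}$. By (L1)--(L3),
\[\Ext^1_G(\pa,\pi_R(D))=\cH_{\sm}\oplus\bigoplus_{\sigma,\ I\subsetneq\Phi}Ec_{\sigma,I}.\]
Define a linear map $\mathbf t$ from this space to $\bigoplus_\sigma\End_E(D_\sigma)\oplus\cH$ by
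\begin{equation}\label{deft}
\mathbf t(\gamma)=(0,\gamma),\qquad \mathbf t(c_{\sigma,I})=(a_{\sigma,I},\ \Delta_{\sigma,I}\psi_{\sigma,I}).
\end{equation}

\begin{lem}\label{same}
The kernel of $\mathbf t$ consists of the sums $\sum_{\sigma,\,I\neq\emptyset}x_{\sigma,I}c_{\sigma,I}$ such that $\sum_Ix_{\sigma,I}a_{\sigma,I}=0$ for every $\sigma$. The representation $\pi(D)$ of \cite{BD25} is the tautological extension of $\pa\otimes\ker\mathbf t$ by $\pi_R(D)$. Omitting the very critical pairs from the construction gives $\pi(D)^\flat$.
\end{lem}

\begin{proof}
In a basis of eigenvectors, the diagonal entry of $a_{\sigma,I}$ at $\varphi$ is $\Delta_{\sigma,I}$ if $\varphi\notin I$, and $0$ otherwise. So a linear relation among the $a_{\sigma,I}$ also holds among the $\Delta_{\sigma,I}\psi_{\sigma,I}$. It cannot involve $a_{\sigma,\emptyset}$, because the other $a_{\sigma,I}$ have image in $F^1_\sigma$. This describes $\ker\mathbf t$.

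By the proof of \cite[Prop.~2.2.11]{BD25}, the kernel of the map $t_{D_\sigma}$ used to define $\pi(D)$ lies in the span of the $c_{\sigma,I}$ with $I\neq\emptyset$. By Step 3 of the proof of \cite[Prop.~2.2.4]{BD25}, $t_{D_\sigma}(c_{\sigma,I})$ is the map $a:D_\sigma\to F^i_\sigma$ with the following property. For $x\in\bigwedge^{n-i-1}F^i_\sigma$ and $y\in D_\sigma$, the coordinate of $x\wedge a(y)$ in $\det F^i_\sigma$ equals the coordinate of $x\wedge y$ in $\det(D_\sigma/D_{\sigma,I})$. By Cramer's rule $a=a_{\sigma,I}$. The last assertion is \cite[Prop.~2.6.3]{BD25}.
\end{proof}

The next lemma refines the argument of \cite[Thm.~2.3.10]{BD25}. We drop $\sigma$ from the notation.

\begin{lem}\label{recover}
Let $F'^\bullet$ be a second full flag in $D_\sigma$, with associated pairs $(\Delta'_I,a'_I)$. Suppose given $\mu_I\in E^\times$ for each $I\neq\emptyset$ with $a'_I\neq0$. Suppose that $\Delta'_I=\mu_I\Delta_I$ for these $I$, and that $a'_I\mapsto\mu_Ia_I$ extends to a linear map $\Lambda$. Then an automorphism of the $\varphi^f$-module $D_\sigma$ carries $F^\bullet$ to $F'^\bullet$.
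\end{lem}

\begin{proof}
The $a_I$ with $\vert I\vert=i$ span the space $\mathfrak r_i$ of maps $D_\sigma\to F^i$ which are scalar on $F^i$ (\cite[Lemma 2.2.5(i)]{BD25}). Hence $\Lambda(\mathfrak r'_i)\subset\mathfrak r_i$. Let $e_1,\dots,e_n$ be a basis of eigenvectors, and let $y$ and $y'$ span $F^{n-1}$ and $F'^{n-1}$. For $I_j:=\Phi\setminus\{\varphi_j\}$ we may normalize $a_{I_j}=y\otimes e_j^*$ and $\Delta_{I_j}=e_j^*(y)$, and likewise for $F'$. Put $\mu:=\mathrm{diag}(\mu_{I_j})$. Then $y'=\mu y$, and $\Lambda(y'\otimes\xi)=y\otimes\xi\mu$ for every linear form $\xi$.

Let $1\leq i<n-1$ and let $\xi$ vanish on $F'^i$. Then $y'\otimes\xi\in\mathfrak r'_i$, so $y\otimes\xi\mu$ is scalar on $F^i$. It has rank at most one and $\dim F^i\geq2$, so $\xi\mu$ vanishes on $F^i$. Therefore $\mu F^i=F'^i$.
\end{proof}

\section{Exact functors and the Steinberg variety}

This section is algebraic. Its result, Theorem \ref{algebra}, describes an exact functor on the deformed category $\cO$ whose values carry an action of the functions on the Steinberg variety.

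\subsection{Some ideals on the Steinberg variety}

Let $X$ be the product, over $\sigma\in\Sigma$, of copies of the $E$-scheme
\[\{(g,\nu,\nu^-):\ g\in\GL_n,\ \nu\text{ upper triangular},\ \nu^-\text{ lower triangular},\ g\nu=\nu^-g\}.\]
We usually omit the index $\sigma$. View $\nu$ as an endomorphism of the trivial bundle $\cD$ of rank $n$. It preserves the standard flag $\cD_i$, and the flag $F^i$ cut out by the first $i$ rows of $g$. The group $B^-\times B$ acts on $X$ by changing the bases adapted to these flags. Let $t_j$ and $h_b$ be the diagonal entries of $\nu$ and $\nu^-$. We call the $t_j-t_k$ roots, and write $(t)$ for the ideal generated by all the $t_j$.

For $w\in W$, consider the cell $B^-\dot wB$, where $\dot w$ has entries $1$ at the positions $(b,w(b))$. Over this cell $X$ is a vector bundle, of total dimension $(n^2+n)\vert\Sigma\vert$, on which $h_b=t_{w(b)}$. Let $X_w$ be its closure. Then $X$ is a reduced complete intersection with irreducible components $X_w$. The $X_w$ are Cohen--Macaulay, and $X$ and the $X_w$ are flat over $E[t]$ (\cite[Thm.~2.2.1]{BR12}, \cite[\S 2.2 and Prop.~2.3.3]{BHS19}). Our $X_e$ is the component indexed by $w_0$ in \cite{BHS19}.

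Let $\cO$ be the coordinate ring of $X$. For $\Omega\subset W$, let $\cO^\Omega$ be the ring of $\bigcup_{w\in\Omega}X_w$, and let $\cO_\Omega$ be the ideal of functions vanishing on all $X_w$ with $w\notin\Omega$. Put
\[\ol\cO:=\cO^{\{e\}}/(t),\qquad\cG:=\cO/(t).\]
The first ring is Cohen--Macaulay and the second is Gorenstein. Multiplication by an element of $\cO_{\{e\}}$ defines a map $\ol\cO\to\cG$.

For $s=s_i$, let $\Delta_s=\Delta_i$ be the upper left $i\times i$ minor of $g$. Let $\Delta$ be the product of the $\Delta_s$ over all simple reflections of $W$. Since $\Delta_s$ vanishes on $X_w$ when $w\geq s$, we have $\Delta\in\cO_{\{e\}}$ and $\Delta/\Delta_s\in\cO_{\{e,s\}}$. Let $a_i$ be $\Delta_i$ times the projector onto $F^i$ along $\cD_i$. Up to the unit $\det g$, the pair $(\Delta_i,a_i)$ is the determinant and the adjugate of $F^i\to\cD/\cD_i$, so $a_i$ is regular. Put $t_0=0$, $\Delta_0=1$ and $a_0=\mathrm{id}$. Over the open cell, $\nu$ acts on the line $\cD_j\cap F^{j-1}$ by $t_j$. Hence, for each $\sigma$,
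\begin{equation}\label{cramer}
\Delta\,\nu=\sum_{i=0}^{n-1}(t_{i+1}-t_i)\,\frac{\Delta}{\Delta_i}\,a_i\qquad\text{on }X_e.
\end{equation}

We need the structure of $X$ at a point where no positive root other than $\beta=t_j-t_k$ vanishes ($j<k$). Near such a point, $\cD$ is the sum of the plane $\cD'=\ker(\nu-t_j)(\nu-t_k)$ and of eigenlines, compatibly with both flags. So, up to smooth morphisms, $X$ is the analogous scheme for $\GL_2$. If the two flags induce different lines in $\cD'$, then $X$ is smooth at the point. Otherwise, in suitable bases of $\cD'$,
\begin{equation}\label{chart}
g=\begin{pmatrix}u&1\\1&0\end{pmatrix},\qquad\nu=\begin{pmatrix}t_j&z\\0&t_k\end{pmatrix},\qquad h_b=t_k+uz,\qquad h_{b'}=t_j-uz
\end{equation}
for some $b<b'$, and the only remaining equation is $uy=0$, where $y:=t_j-h_b=\beta-uz$. The two components through the point are then $X_w=\{y=0\}$ and $X_{s_\beta w}=\{u=0\}$, where $w(b)=j$ and $w(b')=k$. Both are smooth there, and $w<s_\beta w$.

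\begin{prop}\label{geometry}
Let $s$ be a simple reflection.
\begin{enumerate}
\item The ring $\cO^{\{e,s\}}$ is Cohen--Macaulay.
\item Multiplication by $\Delta^2$ is an isomorphism $\cO/(\nu)\to\cG[\nu]$, and $\cG/\Delta^2\cG$ is a maximal Cohen--Macaulay $\cG$-module. Here $(\nu)$ is the ideal of entries of $\nu$.
\item The images of $\cO_{\{e\}}$ and $\cO_{\{e,s\}}$ in $\ol\cO$ are generated by $\Delta$ and by $\Delta/\Delta_s$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
By taking tensor products we may assume $\vert\Sigma\vert=1$. Write $s=s_i$, $\alpha=t_{i+1}-t_i$ and $\Delta'=\Delta/\Delta_s$.

(i) The kernel of $\cO^{\{e,s\}}\to\cO^{\{e\}}$ is an ideal of $\cO^{\{s\}}$. It contains $t_i-h_i$, which equals $-\alpha$ on $X_s$. By \eqref{chart}, it is generated by this element at the generic points of the Cohen--Macaulay ring $\cO^{\{s\}}/\alpha$, hence everywhere. So $\cO^{\{e,s\}}$ is an extension of $\cO^{\{e\}}$ by $\cO^{\{s\}}$.

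(ii) Over $E[\GL_n]$, the ring $\cG$ is defined by a regular sequence of $n^2$ linear forms in $n^2$ variables. The determinant of this system is invariant under the two unipotent groups. Evaluating on diagonal $g$ shows that it is $\pm\Delta^2\det g$. The first claim is now \cite[Cor.~2.3.10]{BH93}. For the second, apply $\Hom_\cG(-,\cG)$ to the sequence $0\to(\nu)\to\cG\to\cO/(\nu)\to0$ of maximal Cohen--Macaulay modules.

(iii) Let $Z_0\cong\GL_n$ be the locus $\nu=0$. Let $Z_s$ be the reduced locus
\[\Delta_i=0,\qquad\operatorname{rank}\nu\leq1,\qquad\nu(\cD)\subset\cD_i\cap F^i,\qquad\nu(\cD_i+F^i)=0.\]
Where $\Delta'\neq0$, the bundle $\cD$ is the sum of the plane $\cD_{i+1}\cap F^{i-1}$ and of lines $\cD_j\cap F^{j-1}$. So the chart \eqref{chart} applies along $Z_s$ on this open set. In it $\ol\cO$ is given by $uz=0$ and $\cG$ by $u^2z=0$, while $Z_0=\{z=0\}$ and $Z_s=\{u=0\}$. The locus $Z_s$ is irreducible (see Step 3). Thus $Z_0$ and $Z_s$ are components of $\operatorname{Spec}\ol\cO$, along which it is generically reduced. Let $\fp_0$ and $\fp_s$ be their ideals.

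\medskip\noindent\textbf{Step 1}: \emph{The image $\ol f\in\ol\cO$ of $f\in\cO_{\{e,s\}}$ is supported on $Z_0\cup Z_s$. If $f\in\cO_{\{e\}}$, it is supported on $Z_0$.}

On $X_e$ with the roots inverted, let $p_l$ be the spectral projector of $\nu$ for $t_l$, and put $p_{ll'}:=\bigwedge^2(p_l+p_{l'})$. Since $X_e$ is Cohen--Macaulay and flat over $E[t]$, regularity on $X_e$ can be tested above the generic point of each hyperplane $t_j=t_k$. There $p_j+p_k$ and the other $p_l$ are regular. So is $p_j$, except in the situation \eqref{chart}, where $p_j\vert_{\cD'}=\smat{1&1/u\\0&0}$. In that situation all the $up_l$ and $up_{ll'}$ are regular. Moreover $u$ divides $t_j-t_k$ on $X_e$, and $u$ divides $f$ unless $(j,k)=(i,i+1)$.

It follows that $fp_l$ for $l\neq i,i+1$, as well as $f(p_i+p_{i+1})$ and all the $\alpha fp_l$ and $\alpha fp_{ll'}$, are regular on $X_e$. Consequently
\[f\nu\equiv\alpha fp_{i+1}\equiv-\alpha fp_i\pmod{(t)},\qquad\alpha f\textstyle\bigwedge^2\nu=\sum_{l<l'}t_lt_{l'}\,\alpha fp_{ll'}\equiv0\pmod{(t)^2}.\]
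By flatness, the second congruence gives $\ol f\bigwedge^2\nu=0$. Now $p_i$ has image in $\cD_i$ and kills $F^i$, while $p_{i+1}$ has image in $F^i$ and kills $\cD_i$. So the first congruence gives the linear conditions on $\nu$ which define $Z_s$. If $f\in\cO_{\{e\}}$, all the $fp_l$ are regular, and then $\ol f\nu=0$.

\medskip\noindent\textbf{Step 2}: \emph{An element of $\ol\cO$ supported on $Z_0$ is a multiple of $\Delta$.}

Such an element vanishes on every $Z_{s_j}$. Its restriction to $Z_0$ therefore vanishes on every divisor $\Delta_j=0$, and is a multiple of $\Delta$. After subtracting that multiple, we get an element vanishing at all generic points of $\ol\cO$, hence zero. This proves the statement about $\cO_{\{e\}}$.

\medskip\noindent\textbf{Step 3}: \emph{The module $\cG[\fp_s]$ is generated by $x\Delta'^2$, where $x:=t_i-h_{i+1}$.}

This is the canonical module of $Z_s$, up to a line bundle. We first show that it is invertible. Put $k=n-i$. Recording the matrices of $F^i\to\cD/\cD_i$ and of $\nu:\cD/\cD_i\to F^i$ gives a smooth map, with irreducible fibres, from $Z_s$ to
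\[\{(U,U')\in M_k^2:\ UU'=U'U=0,\ \det U=0,\ \operatorname{rank}U'\leq1\}.\]
This variety is the image of the vector bundle $\Hom(E^k/l,H)\oplus\Hom(E^k/H,l)$ over the product $\mathbb P^{k-1}\times\mathbb P^{k-1}$ of the spaces of lines $l$ and hyperplanes $H$. The bundle is homogeneous and completely reducible, so its image is normal by Kempf's theorem \cite{Ke76}. The map onto the image is an isomorphism away from the locus where $U'=0$ and $\operatorname{rank}U\leq k-2$, which has codimension $2$ in the bundle. The determinant of the bundle is $\cO(-k,-k)$, so its total space has trivial canonical class. Hence $\cG[\fp_s]$ is invertible on $Z_s$.

Both $\Delta$ and $x\Delta'$ lie in $\cO_{\{e\}}$, and $x=uz$ in the chart. Step 1 and a check at the generic points of $Z_0$ and $Z_s$ therefore give
\begin{equation}\label{killed}
\Delta\Delta'\in\cG[\fp_0\cap\fp_s],\qquad x\Delta'\ol f\in\cG[\fp_s]\quad\text{for all }f\in\cO_{\{e,s\}}.
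\end{equation}
Let $S=Z_0\cap Z_s$, and let $S^\circ\subset S$ be the open set where $\cD_i\cap F^i$ is a line. Near a point of $S^\circ$, the reduced union $Z_0\cup Z_s$ is the hypersurface $\theta\Delta_i=0$ in $\GL_n\times\mathbb A^1$, with $\nu=\theta a_i$. So its canonical module $\cG[\fp_0\cap\fp_s]$ has a local generator $\xi$. Then $\cG[\fp_0]$ is generated by $\Delta_i\xi$, and $\cG[\fp_s]$ by $\theta\xi$. By (ii), $\Delta_i\cdot\Delta\Delta'$ generates $\cG[\fp_0]$, so we can take $\xi=\Delta\Delta'$. In the chart $\theta\Delta_i=-uz$, and hence $\theta\xi=-x\Delta'^2$.

The section $x\Delta'^2$ of the line bundle $\cG[\fp_s]$ thus has no zero on $S^\circ$. It has none on $S$, because $S\setminus S^\circ$ has codimension at least $2$ in $S$. It has none on $Z_s$, because its zero locus is closed and stable under scaling $\nu$.

\medskip
Finally let $f\in\cO_{\{e,s\}}$. By \eqref{killed} and Step 3, after subtracting a multiple of $\Delta'$ we have $x\Delta'\ol f=0$ in $\cG$. The chart then shows that $\ol f$ vanishes at the generic point of $Z_s$. By Steps 1 and 2, it is a multiple of $\Delta$.
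\end{proof}

\subsection{The antidominant projective}\label{catO}

Let $A=E[[t_{j,\sigma}]]$ be the completed symmetric algebra of $\mathfrak t$, with maximal ideal $\fm_A$. Let $\cC$ be the deformed category $\cO$. Its objects are the finitely generated $U(\fg)\otimes A$-modules $M=\bigoplus_\mu M_\mu$, with $\mu$ integral, on which the positive root vectors are locally nilpotent, and such that $x\in\mathfrak t$ acts on $M_\mu$ by $\mu(x)+x\in A$. Let $\wt M_w$ be the deformed Verma module of highest weight $w\cdot\lambda$, and $\wt M_w^\vee$ its dual. Dropping the tilde means reducing modulo $\fm_A$.

Let $\wt P$ be the projective cover in $\cC$ of the simple module $M_{w_0}$. We use the following standard facts (\cite{So90}, \cite{Fi03}, \cite{Hu08}). The module $\wt P$ is self-dual. It has a Verma flag in which each $\wt M_w$ occurs once, and the flag can be arranged along any total order refining the Bruhat order, with $\wt M_e$ at the bottom. Its endomorphism ring is
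\[C=A\otimes_{A^W}A\subset\prod_{w\in W}A,\]
which is generated over $A$ by the elements $h_b=(t_{w(b)})_w$. Every $M_w$ has socle $M_{w_0}$.

If $M$ is a $C$-module without $A$-torsion, then $M\otimes_A\operatorname{Frac}A$ decomposes according to $W$. For $\Omega\subset W$, let $M_\Omega$ be the submodule of elements whose components outside $\Omega$ vanish. It is the submodule killed by an ideal of $C$, so its formation commutes with exact functors.

For a simple reflection $s$, let $Y_s\subset M_e^\vee$ be the submodule generated by the line of weight $s\cdot\lambda$. It is the non-split extension of the simple module of highest weight $s\cdot\lambda$ by $L$.

\begin{lem}\label{images}
There is a surjection $\wt P\to\wt M_e^\vee$ with kernel $\wt P_{W\setminus\{e\}}$. The images of $\wt P_{\{e\}}=\wt M_e$ and of $\wt P_{\{e,s\}}$ in $M_e^\vee$ are $L$ and $Y_s$.
\end{lem}

\begin{proof}
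The surjection is dual to $\wt M_e\subset\wt P$. By the Verma flag, $\wt P_{\{e\}}$ is generated by the weight space of $\wt P$ for $\lambda$, and $\wt P_{\{e,s\}}$ by the weight spaces for $\lambda$ and $s\cdot\lambda$.
\end{proof}

Order the indices $(\sigma,b)$ lexicographically. Order $W$ lexicographically by the sequence of values $(w(b))_b$. This total order $\preceq$ refines the Bruhat order. For an interval $\Omega$ of $\preceq$, let $\wt P[\Omega]$ be the corresponding subquotient of the Verma flag.

\begin{lem}\label{flat}
Fix $v\in W$ and indices $b,j$ with $j<v(b)$ and $b<v^{-1}(j)$. Put
\[\Omega=\{w:\ w(a)=v(a)\text{ for }a<b,\ w(b)\geq j\},\qquad\Omega'=\{w\in\Omega:\ w(b)>j\}.\]
Then $h_b-t_j$ induces an injection $\wt P[\Omega']\to\wt P[\Omega]$ whose cokernel is flat over $A$.
\end{lem}

\begin{proof}
The map exists because $h_b-t_j$ kills the submodule $\wt P[\Omega\setminus\Omega']$. It suffices to prove that it is injective modulo $\fm_A$. The socle of a module with a Verma flag is a sum of copies of $M_{w_0}$. So injectivity can be tested after applying the exact functor $\mathbb V=\Hom(\wt P,-)$.

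For $w\in W$ put $\xi_w=\prod_a\prod_k(h_a-t_k)\in C$, where $k$ runs through the indices greater than $w(a)$ which are not of the form $w(a')$ with $a'<a$. Let $d_a(w)$ be the number of these $k$. The component of $\xi_w$ at $w$ is non-zero, and its components at all $w'\succ w$ vanish. Modulo $\fm_A$, the $\xi_w$ are the monomials $\prod_ah_a^{d_a}$ with $0\leq d_a\leq n-a$, which form a basis of the coinvariant algebra $C/\fm_AC$. Hence the $\xi_w$ with $w\in\Omega$ form an $A$-basis of $\mathbb V\wt P[\Omega]$, and likewise for $\Omega'$.

The set $\Omega$ is described by fixing $d_a$ for $a<b$ and requiring $d_b\leq d$, for some $d$. The set $\Omega'$ is described by $d_b<d$. Modulo $\fm_A$, our map raises $d_b$ by one. So it is injective.
\end{proof}

For a positive root $\beta$ and $w<s_\beta w$, let $Q_{w,\beta}$ be the image of the canonical map $\wt M_w/\beta\to\wt M_w^\vee/\beta$. Over the residue field of the prime $(\beta)$ of $A$, the only integral roots are $\pm\beta$. Over this field $\wt M_{s_\beta w}$ is therefore simple, and $\wt M_w$ has length two with simple quotient $Q_{w,\beta}$.

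\subsection{Finite projective dimension}\label{axioms}

Let $\cM$ be an exact $A$-linear functor from $\cC$ to modules over a complete noetherian local $A$-algebra with residue field $E$. Suppose that its values are finite over $A$. Applying $\cM$ to a Koszul complex shows that it sends $A$-flat objects to $A$-free modules. Put
\[\cN:=\cM(\wt P),\qquad\ol\cN:=\cM(M_e^\vee),\]
and let $R'$ be the image of the algebra in $\End_A(\cN)$. It acts on $\cM(M)$ for every subquotient $M$ of $\wt P$. Suppose given a point $(g,\nu,\nu^-)\in X(R')$, with $\nu$ zero modulo the maximal ideal, such that:
\begin{enumerate}[label=(H\arabic*)]
\item the elements $t_j,h_b\in R'$ act on $\cN$ as the elements $t_j,h_b\in C$ do;
\item if $\beta$ is a positive root of the factor $\sigma$ and $w<s_\beta w$, then $\cM(Q_{w,\beta})$ is killed by the ideal $\mathfrak f_\sigma$ of minors of size $n^2-n-1$ of $\ad\nu_\sigma$.
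\end{enumerate}

\begin{thm}\label{algebra}
Multiplication by $\Delta$ induces an isomorphism $\cN/(\nu)\cN\xrightarrow{\sim}\cM(L)\subset\ol\cN$. For each simple reflection $s$ we have $\cM(Y_s)=(\Delta/\Delta_s)\ol\cN$.
\end{thm}

\begin{proof}
We use the following fact repeatedly. Over a Gorenstein local ring $S$, a maximal Cohen--Macaulay module $M$ has a complete resolution. So if $M'$ is finite and of finite projective dimension, then
\begin{equation}\label{tor}
\mathrm{Tor}^S_{>0}(M,M')=0,\qquad\Hom_S(M,S)\otimes_SM'=\Hom_S(M,M').
\end{equation}
We call $(x,y)$ an \emph{exact pair} on a module $M$ if $M[x]=yM$ and $M[y]=xM$.

Let $B^-\dot vB$ be the cell containing the reduction of $g$. Consider the matrices with $1$ at each position $(b,v(b))$, and $0$ to the right of and below these positions. They form a slice transversal to the cell. Their free entries are the $g_{bj}$ with $j<v(b)$ and $b<v^{-1}(j)$. List these entries row by row as $x_1,\dots,x_\ell$, and put $y_r:=t_j-h_b$ if $x_r=g_{bj}$.

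After changing bases we may assume that $g$ lies in the slice. From now on $\cO$ denotes the completed local ring, at our point, of the part of $X$ lying over the slice. That part is smooth over $[X/(B^-\times B)]$. Hence Proposition \ref{geometry} and the description \eqref{chart} remain valid for $\cO$.

\medskip\noindent\textbf{Step 1}: \emph{If $\fq\subset\cO$ lies over a prime $\fp\subset A$ of height at most one, then $\cN_\fq$ has finite projective dimension over $\cO_\fq$.}

Either $\cO_\fq$ is regular, or $\fp=(\beta)$ and we are in the situation \eqref{chart}. In the second case put $x:=t_j-h_{b'}=uz$, and recall that $y=t_j-h_b$. Let $P'$ be the summand of $\wt P_\fp$ for the pair $\{w,s_\beta w\}$. Then $P'[y]=(\wt M_w)_\fp$ and $P'/P'[y]=(\wt M_{s_\beta w})_\fp$. The ring $\End(P')$ is local, so neither of the idempotents $x/\beta$ and $y/\beta$ lies in it.

Thus $y:(\wt M_{s_\beta w})_\fp\to P'$ is non-zero modulo $\beta$, hence injective modulo $\beta$. This gives $yP'=P'[x]$. Similarly $P'[y]/xP'$ is a proper quotient of $(\wt M_w/\beta)_\fp$, hence a quotient of $(Q_{w,\beta})_\fp$.

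The endomorphism $\ad\nu$ is invertible on a summand of $\End(\cD)$ of rank $n^2-n-2$, and has an entry $\pm z$ on $\End(\cD')$. So $z\in\mathfrak f_\sigma\cO_\fq$. Applying $\cM$ and using (H2), we get
\[\cN_\fq[x]=y\cN_\fq,\qquad z\cN_\fq[y]\subset x\cN_\fq=zu\cN_\fq.\]
On $\cN_\fq[y]$ we have $uz=\beta$, so $z$ is injective there. Since $u\cN_\fq\subset\cN_\fq[y]$, we conclude that $\cN_\fq[y]=u\cN_\fq$. Also $\cN_\fq[u]\subset\cN_\fq[x]=y\cN_\fq$. Hence $(u,y)$ is an exact pair on $\cN_\fq$, as it is on $\cO_\fq$. It follows that $\cN_\fq\otimes^L\cO_\fq/u=\cN_\fq/u$. As $\cO_\fq/u$ is regular, the claim follows.

\medskip\noindent\textbf{Step 2}: \emph{Put $\cO_r=\cO/(x_1,\dots,x_r)$. Each $\cO_r$ is a complete intersection of the same dimension as $\cO$, the pair $(x_r,y_r)$ is exact on $\cO_{r-1}$, and $\cO_\ell$ is regular.}

The $(b,j)$ entry of $g\nu-\nu^-g$ is
\[g_{bj}(t_j-h_b)+\sum_{k<j}g_{bk}\nu_{kj}-\sum_{a<b}\nu^-_{ba}g_{aj}.\]
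At the positions other than those of the $x_r$, these equations have independent linear terms. They define a regular ring $S$ of dimension $\dim\cO+\ell$, and $S/(x_1,\dots,x_\ell)$ is regular too. The equation $f_r$ at the position of $x_r$ is congruent to $x_ry_r$ modulo $(x_1,\dots,x_{r-1})$. So
\[\cO_r=S/(x_1,\dots,x_r,f_{r+1},\dots,f_\ell).\]
Being a quotient of $\cO$, this ring has dimension at most $\dim S-\ell$, so it is a complete intersection of that dimension. In particular $\cO_{r-1}$ is the quotient of a ring by the non-zero-divisor $x_ry_r$. This gives the exact pair.

\medskip\noindent\textbf{Step 3}: \emph{The module $\cN$ has finite projective dimension over $\cO$.}

Put $\cN_r=\cN\otimes\cO_r$. We show by induction that $\cN_r$ is $A$-free and that $(x_r,y_r)$ is exact on $\cN_{r-1}$. Suppose that $\cN_{r-1}$ is free. Write $x_r=g_{bj}$, and take $\Omega,\Omega'$ as in Lemma \ref{flat}.

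Reading a matrix of the slice row by row shows two things. It lies in a cell indexed by some $w\preceq v$, and $x_1,\dots,x_{r-1}$ vanish on it exactly when $w\in\Omega$. By (H1), both $\cN_{r-1}$ and $\cM(\wt P[\Omega])$ are therefore the torsion-free quotient $\cN/\cN_{W\setminus\Omega}$. By Lemma \ref{flat}, the modules
\[\cN_{r-1}/y_r\cN_{r-1},\qquad\cN_{r-1}[y_r]=\cM(\wt P[\Omega\setminus\Omega']),\qquad\cN_{r-1}/\cN_{r-1}[y_r]=\cM(\wt P[\Omega'])\]
are $A$-free. By Steps 1 and 2 and \eqref{tor}, the pair $(x_r,y_r)$ is exact on $\cN_{r-1}$ after localizing at any prime of $A$ of height at most one. So
\[x_r:\cN_{r-1}/y_r\cN_{r-1}\longrightarrow\cN_{r-1}[y_r]\]
is a map of finite free $A$-modules which is an isomorphism in codimension one. It is therefore an isomorphism. Thus the pair is exact, and $\cN_r=\cM(\wt P[\Omega'])$ is free.

The periodic resolutions given by the exact pairs now show that $\cN\otimes^L_\cO\cO_\ell=\cN_\ell$. Since $\cO_\ell$ is regular, the claim follows.

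\medskip\noindent\textbf{Step 4}: \emph{Conclusion.}

Let $\Omega$ be $\{e\}$ or $\{e,s\}$. The ring $\cO^\Omega$ is Cohen--Macaulay, so \eqref{tor} gives
\[\cM(\wt P_\Omega)=\cN_\Omega=\Hom_\cO(\cO^\Omega,\cN)=\cO_\Omega\cN.\]
By Lemma \ref{images} and Proposition \ref{geometry}(iii), $\cM(L)=\Delta\ol\cN$ and $\cM(Y_s)=(\Delta/\Delta_s)\ol\cN$. By \eqref{cramer}, the surjection $\Delta:\cN\to\cM(L)$ factors through $\cN/(\nu)\cN$. Finally, $\cN/(t)\cN$ has finite projective dimension over $\cG$. By Proposition \ref{geometry}(ii) and \eqref{tor}, the composite
\[\cN/(\nu)\cN\xrightarrow{\ \Delta\ }\ol\cN\xrightarrow{\ \Delta\ }\cN/(t)\cN\]
is injective. Hence so is its first arrow.
\end{proof}

\section{Local-global compatibility}

We check (H1) and (H2) for finite slope forms, and then prove the theorems of the introduction. Put $\sM:=\Hom_G(\pa,\Pi[\fm])$, a space of dimension $m$.

\subsection{Families of Galois representations}

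We recall some standard facts (see \cite[\S 3.1]{BD25} and \cite[\S 3.1]{BHS17}). For a small compact open subgroup $H\subset G$, the restriction $\Pi\vert_H$ is a finite sum of copies of $C^{\an}(H,E)$. The locally algebraic vectors are dense in $\Pi$. They are given by classical automorphic forms, so the Hecke action on them is semisimple. The completed Hecke algebra $\mathbb T$ carries an $n$-dimensional determinant of $\Gal(\ol F/F)$. The rigid analytic functions on the generic fibre of $\operatorname{Spf}\mathbb T$ act continuously on $\Pi$.

Let $\fX$ be the reduced Zariski closure of the classical points in this generic fibre. By density, the action factors through $\cO(\fX)$. Let $R$ be the completed local ring of $\fX$ at $\rho$, and write $\fm$ also for its maximal ideal. Since $\rho$ is absolutely irreducible, the determinant comes from a representation on a neighbourhood of $\rho$ (\cite{Ch14}). In particular we have deformations $\rho_R$ and $r_R$. Statements about them refer to all artinian quotients of $R$.

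The module $D_{\mathrm{pdR}}(r_R)_\sigma$ is free over $R$ and deforms $D_\sigma$. It carries a Hodge flag and Fontaine's operator $\nu_\sigma$, which preserves this flag (\cite{Fo04}, \cite[\S\S 3.1--3.2]{BHS19}). We choose the sign of $\nu$ so that the Sen weights are the $k_{b,\sigma}+h_{b,\sigma}$, where the $h_{b,\sigma}$ are the eigenvalues of $\nu_\sigma$ on the graded pieces. A deformation of $r$ is de Rham exactly when all the $\nu_\sigma$ vanish. Let $\mathfrak f_\sigma\subset R$ be the ideal of minors defined in (H2).

\begin{lem}\label{closed}
\begin{enumerate}
\item The representation $\rho_R$ is de Rham at the $p$-adic places not above $\wp$.
\item Let $k\geq1$. Let $J_{\sigma,k}\subset\cO(\fX)$ be the ideal of the set of classical points at which two of the $\sigma$-Hodge--Tate weights differ by $k$. Then $\mathfrak f_\sigma\subset J_{\sigma,k}R$.
\end{enumerate}
\end{lem}

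\begin{proof}
The Cayley--Hamilton algebra of the determinant is finite over $\mathbb T$, and is an Azumaya algebra over the absolutely irreducible locus (\cite{Ch14}, \cite{WE18}). Take the closure of this locus in the Grassmannian of rank $n^2$ quotients of the algebra, and pull it back to $\fX$. We obtain a proper map $\fX'\to\fX$ which is an isomorphism over the irreducible locus. On $\fX'$ there is a vector bundle $\mathcal B$ with continuous left and right Galois actions, whose fibre at an irreducible point $x$ is $\End(\rho_x)$.

Let $Z$ be a set of points of $\fX$, and let $\mathfrak V\subset\fX'$ be a Zariski closed subset containing the irreducible points of $Z$. The union of the image of $\mathfrak V$ and of the reducible locus is Zariski closed. So, near $\rho$, the Zariski closure of $Z$ is contained in $\mathfrak V$.

(i) Let $Z$ be the set of all classical points. Let $\mathfrak V$ be the locus where the left action on $\mathcal B$ is de Rham at the given place, with weights in a fixed large interval. By Berger and Colmez \cite{BC08}, this locus is closed, and a family over a reduced base which lies in it pointwise is de Rham as a family.

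(ii) Let $\Gal(\ol K/K)$ act on $\mathcal B$ by conjugation. Fix an integer $c$ larger than $k$ and than all differences of Hodge--Tate weights of $r$. Locally on $\fX'$, consider the $\sigma$-part of $t^{-c}D^+_{\mathrm{dif}}(\mathcal B)/t^cD^+_{\mathrm{dif}}(\mathcal B)$, where $t$ here denotes Fontaine's period. It is a finite projective module over $K'\otimes_{K,\sigma}\cO_{\fX'}$, for a finite cyclotomic extension $K'$ of $K$. It has a linear operator $\nabla$, and its formation commutes with base change (\cite{BC08}, \cite{Be15}).

Let $\mathfrak V$ be the closed locus where $\operatorname{coker}\nabla$ has rank at least $n+2$. It is cut out by the Fitting ideal $\mathrm{Fit}_{n+1}(\operatorname{coker}\nabla)$. At a de Rham point this rank counts the weights of $\ad\rho_x$ in the range given by $c$. At the points defining $J_{\sigma,k}$, these weights include $k$, $-k$, and $0$ with multiplicity $n$. So near $\rho$ the Fitting ideal vanishes on the reduced subspace defined by $J_{\sigma,k}$.

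Over an artinian quotient of $R$, the generalized kernel of $\nabla$ is $K'\otimes_{K,\sigma}\End(D_{\mathrm{pdR}}(r_R)_\sigma)$, and $\nabla$ acts on it by $\pm\ad\nu_\sigma$ (\cite[\S 3]{Fo04}). The Fitting ideal is therefore generated by $\mathfrak f_\sigma$.
\end{proof}

For a tangent vector $d\in(\fm/\fm^2)^\vee$, write $\nu(d)\in\bigoplus_\sigma\End_E(D_\sigma)$ for the derivative of $\nu$ along $d$.

\begin{lem}\label{selmer}
If \eqref{star} holds, the map $d\mapsto\nu(d)$ is injective.
\end{lem}

\begin{proof}
The vector $d$ is determined by the corresponding deformation of $\rho$. This deformation is conjugate self-dual, so it gives a class in $H^1(F^+,\ad\rho)$. If $\nu(d)=0$, the class is de Rham at all $p$-adic places, by Lemma \ref{closed}(i).

As $\rho$ is irreducible, the base change of our automorphic representation to $\GL_n/F$ is cuspidal. So the Weil--Deligne representations of $\rho$ are pure at all finite places (\cite{Ca12}, \cite{Ca14}). Hence $H^1=H^1_f$ at the places prime to $p$, and $H^1_g=H^1_f$ at those above $p$. The class thus lies in $H^1_f(F^+,\ad\rho)$. By \cite[Thm.~1]{Th22}, this group vanishes for the Galois representation of any polarizable regular algebraic cuspidal representation which satisfies \eqref{star}.
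\end{proof}

\begin{lem}\label{automatic}
If \eqref{star} fails, then $\rho\cong\rho\otimes\chi$ for a non-trivial character $\chi$ of $\Gal(F(\zeta_{p^\infty})/F)$ which is unramified at $\wt\wp$. The order of $\chi$ divides both $n$ and the ramification index of $K/\Qp$.
\end{lem}

\begin{proof}
Extend scalars to $\ol{\mathbb Q}_p$. The restriction in \eqref{star} is semisimple, so if it is reducible its endomorphism algebra has dimension greater than one. This algebra is a subrepresentation of the semisimple representation $\ad\rho$, and the abelian group $\Gal(F(\zeta_{p^\infty})/F)$ acts on it with one-dimensional invariants. It therefore contains a character $\chi\neq1$. Then $\rho\cong\rho\otimes\chi$ and $\chi^n=1$.

At $\wt\wp$, the character $\chi$ is crystalline of finite order, hence unramified. So it is trivial on the image in $\mathbb Z_p^\times$ of the inertia group of $K$. The index of this image divides the ramification index of $K$.
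\end{proof}

\subsection{Finite slope forms}

Fix a refinement $\fR$. We build the functor $\cM$ as in \cite[\S 5.2]{BHS19} and \cite[\S 3]{HHS25}, and check (H1).

If $M\in\cC$ has finite length, the Lie algebra action integrates to an action of $B$. The group $N$ acts by exponentials, and $z=\mathrm{diag}(z_j)$ acts on $M_\mu$ by $\mu(z)\eta(z)$, where
\[\eta(z):=\exp\Big(\sum_{j,\sigma}t_{j,\sigma}\,\sigma(\log z_j)\Big).\]
Then $\Hom_\fg(M,\Pi)$ is a smooth representation of $B$. Its $N_0$-invariants carry the usual Hecke action of the dominant monoid $T^+$. Let
\[\cS(M)\subset\Hom_\fg(M,\Pi)^{N_0}\]
be the generalized eigenspace for $\fm$ and $\chi_\fR$.

Let $\widehat T$ be the space of characters of $T$. Let $R_\fR$ be the completed local ring of $\fX\times\widehat T$ at $(\rho,\lambda\chi_\fR)$, with maximal ideal $\fm_\fR$. The universal character can be written $\lambda\eta\boldsymbol\chi$ with $\boldsymbol\chi$ unramified, and this makes $R_\fR$ an $A$-algebra. It acts on $\cS(M)$, with $\boldsymbol\chi$ giving the Hecke action.

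\begin{lem}
The functor $\cS$ is exact and takes finite dimensional values.
\end{lem}

\begin{proof}
The Banach completions of the distribution algebra of $H$ are flat over $U(\fg)$. Hence $\Hom_\fg(-,\Pi)$ is exact on finitely generated modules (see \cite[\S 5.2]{BHS19}), that is, $\Pi$ is an injective $U(\fg)$-module. So $M\mapsto\Hom_\fg(M,\Pi)^{B(\cO_K)}$ is exact.

Fix a strictly dominant $z\in T^+$. Consider the modules $M$ for which this space is the direct sum of a finite dimensional part on which $z-\chi_\fR(z)$ is nilpotent, and a part on which it is bijective. Verma modules have this property, by the Riesz theory of overconvergent forms of fixed weight (\cite[\S 4.2]{Em06}). The property passes to cokernels and extensions, hence to all modules of finite length. Finally, $\cS(M)$ is a functorial direct summand of the finite dimensional part.
\end{proof}

For $M\in\cC$ put $\cM(M):=\varprojlim_r\cS(M/\fm_A^rM)^\vee$. By the Artin--Rees lemma, this is an exact functor to $R_\fR$-modules which are finite over $A$. We take $\cN$ and $R'$ as in \S\ref{axioms}. The Hecke action on locally algebraic vectors is semisimple, and $\chi_\fR$ occurs once in the Jacquet module of $\pi_{\sm}$. Therefore
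\begin{equation}\label{classical}
\cS(L)\cong\sM,\quad\text{and this module is killed by }\fm_\fR.
\end{equation}

\begin{prop}\label{tri}
The $(\varphi,\Gamma)$-module $D_{\mathrm{rig}}(r_{R'})[1/t]$ has a triangulation lifting the one defined by $\fR$, with parameter $\lambda\eta\boldsymbol\chi\delta_B^{-1}(\boxtimes_j\varepsilon^{1-j})$. The induced flags on the $D_{\mathrm{pdR}}(r_{R'})_\sigma$, the Hodge flags and the $\nu_\sigma$ give, in adapted bases, a point of $X(R')$ satisfying {\rm(H1)}.
\end{prop}

\begin{proof}
Let $\mathcal E\subset\fX\times\widehat T$ be the eigenvariety, that is, the support of the dual of the Jacquet module of $\Pi$. The module $\cM(\wt M_w)$ is the completed stalk of this sheaf at $x_w=(\rho,(w\cdot\lambda)\chi_\fR)$, and is zero if $x_w\notin\mathcal E$. The eigenvariety is reduced, and crystalline classical points accumulate at its points of algebraic weight. So, after choosing a lattice and a framing for the family near $\rho$, a neighbourhood of $x_w$ maps to a trianguline variety (\cite[\S 3]{BHS17}; these arguments use neither patching nor any condition on the residual representation).

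By \cite[\S 3.7]{BHS19}, the required triangulation therefore exists over $\widehat\cO_{\mathcal E,x_w}$; algebraic twists of the parameter do not matter after inverting $t$. The Sen weights over this ring are the weights of the parameter of the eigenvariety, which means that $h_b=t_{w(b)}$.

Since $\cN$ is $A$-free, $R'$ embeds in $\prod_w\End_A\cM(\wt M_w)$. Under \eqref{generic}, the existence of a triangulation lifting $\fR$ is a closed condition on deformations, and the triangulation is unique (\cite[Prop.~3.4.6]{BHS19}). Hence it exists over $R'$, with the stated parameter. On its graded pieces $\nu$ acts by the $t_j$ (\cite[\S 3.3]{BHS19}). The equalities $h_b=t_{w(b)}$ give (H1).
\end{proof}

\subsection{The root hyperplanes}

We now check (H2). Fix $\sigma$ and $k\geq1$. Let $\cV\subset C^{\an}(H,E)$ be the closed span of the locally algebraic functions whose highest weight $\mu$ satisfies $\langle\mu+\varrho,\alpha^\vee\rangle=k$ for some simple root $\alpha$ of the factor $\sigma$. It is stable under left and right translation, under both actions of $\fg$, and under multiplication by locally constant functions.

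\begin{lem}\label{density}
Let $\beta$ be any positive root of the factor $\sigma$. Let $A'$ be an artinian local $E$-algebra with residue field $E$. Let $\mu:\mathfrak t\to A'$ be a weight with integral reduction such that $\langle\mu+\varrho,\beta^\vee\rangle=k$. Let $Q$ be the image of the Verma module of weight $\mu$ over $A'$ in its dual. Then every $\fg$-linear map $\phi:Q\to C^{\an}(H,E)$ has image in $\cV$.
\end{lem}

\begin{proof}
Let $H'$ be a small congruence subgroup. Define a function $\Phi_\mu$, supported on $H'$, by $\Phi_\mu(n^-zn)=\mu(z)$ in the Iwahori decomposition. It depends analytically on $\mu$ in the closed unit polydisc of $\mathfrak t^*$. Let $\mathcal Z$ be the closed analytic subspace of this polydisc defined by the equations $\xi(\Phi_\mu)=0$, where $\xi$ runs through the distributions vanishing on $\cV$.

\medskip\noindent\textbf{Step 1}: \emph{If $\mu\in\mathcal Z$ is integral, $\alpha$ is simple and $l:=\langle\mu,\alpha^\vee\rangle<0$, then $s_\alpha\cdot\mu\in\mathcal Z$.}

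Write $\Phi_\mu(g)=\langle v^*,gv\rangle$, the highest matrix coefficient of the Verma module. For $j\geq0$, the function $\langle v^*,e_\alpha^jgf_\alpha^jv\rangle$ is a derivative of $\Phi_\mu$, so it lies in $\cV$. Let $\smat{a&b\\c&d}$ be the $\GL_2$-block of the Levi component of $g$ for the root $\alpha$, viewed in $E$ through the embedding belonging to $\alpha$. Computing in $\GL_2$, this function equals $j!\,l(l-1)\cdots(l-j+1)\,\Psi_j$, where
\[\Psi_j=\Phi_\mu\cdot\Big(\frac da\Big)^j\sum_{r\geq0}\binom{l-j}{r}\binom jr\Big(\frac{bc}{ad}\Big)^r.\]
So $\Psi_j\in\cV$ for all integers $j\geq0$. For $H'$ small, $\Psi_j$ is analytic in $j$ on the closed unit disc. Hence $\xi(\Psi_j)$ vanishes identically for every $\xi$ as above, and $\Psi_{l+1}\in\cV$. But
\[\Psi_{l+1}=\Phi_\mu\cdot\big((ad-bc)/a^2\big)^{l+1}=\Phi_{s_\alpha\cdot\mu}.\]

\noindent\textbf{Step 2}: \emph{The space $\mathcal Z$ contains the hyperplane $\langle\mu+\varrho,\beta^\vee\rangle=k$.}

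If $\beta$ is simple, the dominant integral weights are Zariski dense in the hyperplane, and they lie in $\mathcal Z$ by the definition of $\cV$. Otherwise $\beta=s_\alpha\beta'$ with $\alpha$ simple and $\beta'$ positive of smaller height. The integral weights with $\langle\mu,\alpha^\vee\rangle<0$ are Zariski dense in the hyperplane for $\beta'$. We conclude by induction and Step 1.

In particular, for $\mu$ as in the statement, $\kappa\circ\Phi_\mu\in\cV$ for every $E$-linear form $\kappa$ on $A'$.

\medskip\noindent\textbf{Step 3}: \emph{Conclusion.}

Let $v\in Q$ have weight $\mu$. Such vectors generate $Q$. Using left translations and a partition of $H$, it is enough to show that $\phi(v)\mathbf 1_{H'}\in\cV$ for $H'$ small enough. Let $\xi$ be the linear form $\phi(\cdot)(1)$ on $Q$. Near $1$ we have $\phi(v)(n^-zn)=\xi(n^-\mu(z)v)$, where $n^-$ is expanded as an exponential series.

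Decompose $\xi=\sum_\gamma\xi_\gamma$ according to the weight spaces of $Q$. This only regroups the terms of a convergent power series in the coordinates of $\log n^-$. So the corresponding series of functions converges to $\phi(v)$ on a small $H'$.

Each $\xi_\gamma$ extends to the dual Verma module. It is therefore a sum of forms $q\mapsto\kappa(\langle v^*,Yq\rangle)$, with $Y$ a product of positive root vectors. The function attached to such a form is a left derivative of $\kappa\circ\Phi_\mu$, after absorbing into $\kappa$ the coordinate of $v$. It lies in $\cV$ by Step 2.
\end{proof}

\begin{cor}
The functor $\cM$ satisfies {\rm(H2)}.
\end{cor}

\begin{proof}
Take $k=\langle w(\lambda+\varrho),\beta^\vee\rangle$, which is positive because $w<s_\beta w$. The ideal $J_{\sigma,k}$ kills the locally algebraic vectors of $\Pi$ whose weights occur in the definition of $\cV$, and hence kills their closure. By Artin--Rees, each $Q_{w,\beta}/\fm_A^rQ_{w,\beta}$ is a quotient of a module $Q$ as in Lemma \ref{density}, with $A'=A/(\beta,\fm_A^{r'})$. So every map from it to $\Pi$ lands in that closure. Thus $J_{\sigma,k}$ kills $\cM(Q_{w,\beta})$, and Lemma \ref{closed}(ii) finishes the proof.
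\end{proof}

Theorem \ref{algebra} now applies. Let $(\sigma,I)$ be a pair with $i=\vert I\vert\geq1$. Take the refinement attached to $I$ in \S\ref{reminders}, and put $s=s_{i,\sigma}$. We normalize $(\Delta_{\sigma,I},a_{\sigma,I})$ to be the reduction of $(\Delta_i,a_i)$, in the factor $\sigma$, modulo $\fm_\fR$.

Identify $M_e^\vee$ with the polynomial functions on $N$. Multiplication by $\mathbf 1_{N_0}$ gives a $\fg$-linear map $\iota:Y_s\to V_{\sigma,I}$, which is $N_0$-invariant with Hecke eigenvalue $\chi_\fR$. By Breuil's adjunction formula (\cite[Prop.~4.2]{Br15}, \cite[Lemma 5.2.1]{BHS19}), composition with $\iota$ is a bijection
\[\Hom_G(V_{\sigma,I},\Pi[\fm])\xrightarrow{\ \sim\ }\cS(Y_s)[\fm_\fR]=\big(\cM(Y_s)/\fm_\fR\big)^\vee.\]
Composition with $\iota\vert_L$ gives \eqref{classical}, so we view elements of $\sM$ as linear forms on $\cM(L)$.

\begin{cor}\label{maps}
We have $\fm_\fR\cN=(\nu)\cN$. The formula $v\mapsto v\circ\Delta_s$ defines an isomorphism
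\[f_{\sigma,I}:\sM\xrightarrow{\ \sim\ }\Hom_G(V_{\sigma,I},\Pi[\fm]),\]
and $f_{\sigma,I}(v)$ restricts to $\Delta_{\sigma,I}\,v$ on $\pa$.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{algebra} and \eqref{classical}. That theorem also gives surjections
\[\cN/\fm_\fR\xrightarrow{\ \Delta/\Delta_s\ }\cM(Y_s)/\fm_\fR\xrightarrow{\ \Delta_s\ }\cM(L)\]
whose composite is bijective. So both are bijective. On $\cM(L)$, the element $\Delta_s$ acts by its reduction $\Delta_{\sigma,I}$.
\end{proof}

For $I=\emptyset$ we put $f_{\sigma,\emptyset}(v):=v$.

\subsection{An invariant of extensions}

We attach to each $e\in\Ext^1_G(\pa,\Pi[\fm])$ a tangent vector and a smooth character, and we compute them on the classes $\ell_{\sigma,I}$.

Let $Z$ represent $e$, and let $Z'$ be its push-out along $\Pi[\fm]\subset\Pi$. The Hecke algebra acts on $Z'$, with $\fm$ killing $Z$, and $Z'[\fm]=Z$. Apply $\Hom_\fg(L,-)$ and take the generalized $\fm$-eigenspace. Since $\Pi$ is injective over $U(\fg)$, we obtain an exact sequence of smooth representations
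\[0\longrightarrow\pi_{\sm}\otimes\sM\longrightarrow S_e\longrightarrow\pi_{\sm}\longrightarrow0.\]
Let $\gamma(e)\in\cH_{\sm}\otimes\sM$ be its class. The ideal $\fm$ kills both ends, so its action on $S_e$ is given by an element $d(e)\in(\fm/\fm^2)^\vee\otimes\sM$. Both are linear in $e$. If both vanish, a splitting of $S_e$ gives a section $\pa\to Z'[\fm]=Z$. Thus
\begin{equation}\label{detect}
d(e)=0\text{ and }\gamma(e)=0\quad\Longrightarrow\quad e=0.
\end{equation}

A tangent vector $d$ defines a self-extension of $D_{\mathrm{rig}}(r)[1/t]$. This module is a sum of rank one modules indexed by $\Phi$, and the diagonal components of the extension form an element $\psi(d)\in\cH$, linear in $d$. If the extension is trianguline for a refinement, then $\psi(d)$ is the logarithmic derivative of its parameter (\cite[\S\S 2.4--2.5]{BD25}). Put
\[\Theta(e):=\big(-\nu(d(e)),\ \gamma(e)-\psi(d(e))\big)\in\Big(\bigoplus_\sigma\End_E(D_\sigma)\oplus\cH\Big)\otimes\sM.\]
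By \eqref{detect} and Lemma \ref{selmer}, \emph{the map $\Theta$ is injective under \eqref{star}}.

\begin{prop}\label{compute}
Let $v\in\sM$, $I\subsetneq\Phi$ and $e=f_{\sigma,I}(v)_*\ell_{\sigma,I}$. Then
\[\Theta(e)=(a_{\sigma,I},\ \Delta_{\sigma,I}\psi_{\sigma,I})\otimes v.\]
If $(\sigma,I)$ is very critical, then $e=0$, even without \eqref{star}.
\end{prop}

\begin{proof}
Keep the notation of Corollary \ref{maps}. If $I=\emptyset$, read $i=0$, $Y_s=L$ and $\Delta_s=1$. Let $A\to E[\epsilon]$ send $t_{j,\sigma}$ to $\epsilon$ for $j>i$, and all other variables to $0$. It sends $\eta$ to $1+\psi_{\sigma,I}\epsilon$. Let $\wt Y$ be the image of $\wt M_e$ in $\wt M_e^\vee\otimes_AE[\epsilon]$.

The kernel of $\wt M_e\to L$ is generated by $\fm_A\wt M_e$ and by the lines of weight $s'\cdot\lambda$, for $s'$ simple. Over $E[\epsilon]$, such a line is still singular if $s'\neq s$, and then it maps to zero in the dual. For $s'=s$, the formulas for $\mathfrak{sl}_2$ show that it maps onto $\epsilon$ times the line of that weight. So there is an exact sequence
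\[0\longrightarrow Y_s\xrightarrow{\ \epsilon\ }\wt Y\xrightarrow{\ \mathrm{pr}\ }L\longrightarrow0.\]

Multiplication by $\mathbf 1_{N_0}$ maps $\wt Y$ to $\wt V_{\sigma,I}$, which maps to $Z$. The composite $\phi\in\Hom_\fg(\wt Y,Z')^{N_0}$ is an eigenvector for $\fm$ and $\chi_\fR$. Choose $\phi_0\in S_e^{N_0}$, in the generalized $\chi_\fR$-eigenspace, lifting $\iota\vert_L$. Then
\[\zeta:=\phi-\phi_0\circ\mathrm{pr}\]
has values in $\Pi$, and so lies in $\cS(\wt Y)$. Viewed as a linear form on $\cM(\wt Y)$, it satisfies
\begin{equation}\label{zeta}
\zeta(\epsilon y)=v(\Delta_sy)\qquad\text{for }y\in\cM(Y_s).
\end{equation}
The restriction of $\zeta$ to $Y_s$ is killed by $\fm_\fR$. So $x\mapsto x\zeta$ is a linear map
\[\partial:\fm_\fR/\fm_\fR^2\longrightarrow\cS(L)=\sM.\]
It is a tangent vector of $R'$ with values in $\sM$, because $\wt Y$ is a subquotient of $\wt P$.

As $\phi$ is an eigenvector, $\partial$ restricts to $-d(e)$ on $R$, and $\partial\log\boldsymbol\chi=-\gamma(e)$. By \eqref{zeta} we have $\epsilon\zeta=\Delta_{\sigma,I}v$, that is, $\partial\log\eta=\Delta_{\sigma,I}\psi_{\sigma,I}\otimes v$. Proposition \ref{tri} now gives
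\[-\psi(d(e))=-\gamma(e)+\Delta_{\sigma,I}\psi_{\sigma,I}\otimes v.\]
This is the formula for the second component of $\Theta(e)$.

For the first component, let $y\in\cN$. Then $\Delta y\in\cN_{\{e\}}=\cM(\wt M_e)$, so $\Delta y$ has an image in $\cM(\wt Y)\subset\cM(\wt M_e^\vee\otimes E[\epsilon])$. In this module, \eqref{cramer} reads
\[\nu_\sigma\Delta y=\epsilon\,(\Delta/\Delta_s)\,a_iy,\qquad\nu_\tau\Delta y=0\quad\text{for }\tau\neq\sigma.\]
By \eqref{zeta},
\[(\nu_\sigma\zeta)(\Delta y)=v(a_i\Delta y)=a_{\sigma,I}\,v(\Delta y).\]
Every element of $\cM(L)$ is of the form $\Delta y$. Hence $-\nu(d(e))=\partial\nu=a_{\sigma,I}\otimes v$.

If $a_{\sigma,I}=0$, the linear form $y\mapsto\zeta(\Delta y)$ vanishes on $(\nu)\cN=\fm_\fR\cN$. Then $\partial=0$, so $d(e)=\gamma(e)=0$, and $e=0$ by \eqref{detect}.
\end{proof}

\subsection{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{always}]
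(i) A map $C_{\sigma,I}\to\Pi[\fm]$ is a map on $V_{\sigma,I}$ which vanishes on $\pa$. So the dimensions are given by Corollary \ref{maps}. By the same corollary and the definition of $\pi_R(D)$, there is a unique map
\[\jmath:\pi_R(D)\otimes\sM\longrightarrow\Pi[\fm]\]
which extends the evaluation map on $\pa\otimes\sM$ and satisfies $\jmath(q_{\sigma,I}(\cdot)\otimes v)=f_{\sigma,I}(v)$. The socle of its source is the sum of $\pa\otimes\sM$ and of the $C_{\sigma,I}\otimes\sM$ for critical $(\sigma,I)$. The map $\jmath$ is injective on each of these isotypic components. Hence it is injective.

(ii) The image of $\ell_{\sigma,I}$ in $\Ext^1_G(\pa,C_{\sigma,I})$ is the class of $W_{\sigma,I}$. So this is the last assertion of Proposition \ref{compute}.

(iii) Let $\jmath':\pi(D')^\flat\hookrightarrow\Pi[\fm]$. Comparing locally algebraic vectors shows that $D'$ has the same weights and Frobenius eigenvalues as $D$. So we may identify $D'_\sigma$ with $D_\sigma$ as a $\varphi^f$-module. Fix $\sigma$ and drop it from the notation. Let $v\neq0$ be the restriction of $\jmath'$ to $\pa$.

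For $I\neq\emptyset$ with $a'_I\neq0$, Corollary \ref{maps} gives $\jmath'\circ q'_I=f_I(v_I)$ for some $v_I\neq0$, and $\Delta'_Iv=\Delta_Iv_I$. Suppose that $\sum x_Ia'_I=0$. Then the class $\sum x_Ic'_I$ becomes trivial in $\pi(D')^\flat$, so $\sum x_If_I(v_I)_*\ell_I=0$. Applying $\Theta$ gives $\sum x_Ia_I\otimes v_I=0$. Choose a linear form on $\sM$ which takes the value $1$ at $v$ and a non-zero value $\mu_I$ at each $v_I$. The hypotheses of Lemma \ref{recover} then hold, and $D'_\sigma\cong D_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the map
\[\jmath_*:\Ext^1_G(\pa,\pi_R(D))\otimes\sM\longrightarrow\Ext^1_G(\pa,\Pi[\fm]).\]
We have $\Theta\circ\jmath_*=\mathbf t\otimes\mathrm{id}$, with $\mathbf t$ as in \eqref{deft}. On the classes $c_{\sigma,I}$ this is Proposition \ref{compute}. A class $\gamma\otimes v$ with $\gamma\in\cH_{\sm}$ comes from a locally algebraic extension, so it has $d=0$ and smooth class $\gamma\otimes v$.

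Under \eqref{star} the map $\Theta$ is injective. Hence $\ker\jmath_*=\ker\mathbf t\otimes\sM$. Every map $\pa\to\Pi[\fm]$ factors through $\jmath$, so the long exact sequence gives
\[\Hom_G\big(\pa,\ \Pi[\fm]/(\pi_R(D)\otimes\sM)\big)\xrightarrow{\ \sim\ }\ker\mathbf t\otimes\sM.\]
Take the preimage in $\Pi[\fm]$ of the $\pa$-isotypic part of the socle of this quotient. It is the tautological extension of $\pa\otimes\ker\mathbf t\otimes\sM$ by $\pi_R(D)\otimes\sM$. By Lemma \ref{same}, it is $\pi(D)\otimes\sM$.

The quotient $\pi(D)/\pa$ embeds in $\bigoplus_{\sigma,I}W_{\sigma,I}$, and this identifies $\pa\otimes\ker\mathbf t$ with a direct summand of the top layer. By (L4), the map $\Ext^1_G(\pa,\pi(D))\to\Ext^1_G(\pa,\pa\otimes\ker\mathbf t)$ is therefore zero. It follows that
\[\Ext^1_G(\pa,\pi(D))=\Ext^1_G(\pa,\pi_R(D))/\ker\mathbf t.\]
So $\Ext^1_G(\pa,\pi(D)\otimes\sM)$ injects into $\Ext^1_G(\pa,\Pi[\fm])$. This is the vanishing asserted in (i).

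Finally, $\pi(D)$ depends only on the isomorphism classes of the $D_\sigma$. So (ii) follows from (i) and Theorem \ref{always}(iii).
\end{proof}

\end{document}
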